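\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\proof}{\noindent{\em Proof.\ }}
\newcommand{\eproof}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}

\begin{document}

\begin{titlepage}

\begin{center}
{\Large\bf Conformal restriction and the exact asphericity\\[1mm] of critical clusters and loops}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
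\end{center}

\vspace{1cm}

\noindent
A conformal restriction ensemble is a measure on connected planar sets, each carrying a mass distribution of dimension $d$, that is covariant under locally defined conformal maps with a central charge $c$. Examples are the scaling limit of critical percolation clusters, the self-avoiding (SLE$_{8/3}$) loop, and the loops of the conformal loop ensembles CLE$_\kappa$. We study the shape of a set of given total mass. We prove that if $c=0$, its asphericity is exactly $d^2/((d+1)(d+2))$. This gives $8/35$ for self-avoiding loops, $49/165$ for percolation hulls and $8281/25993$ for percolation clusters. For $c\neq0$ we find the exact correction, which has the sign of $c$ for every CLE$_\kappa$. For $c=0$ we also show that the shape moments of each higher order are determined by the integral of a polynomial in the Gauss curvature and its derivatives. For site percolation on the triangular lattice, we prove that the asphericity of a cluster of exactly $n$ sites converges to the value above. This rests on a local limit theorem, which also gives the cluster size exponent pointwise, $\PP(|\cC|=n)=n^{-96/91+o(1)}$. The main tool is a conformal Ward identity, written in terms of conformal derivatives, that remains valid at fixed mass.

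\vfill

\end{titlepage}

\tableofcontents

\section{Introduction}

Two-dimensional critical models have two descriptions. Conformal field theory (CFT) deals with local fields and the Virasoro algebra, while Schramm-Loewner evolution (SLE) and conformal loop ensembles (CLE) deal with random sets. Doyon \cite{D} related the two through the shapes of loops. In his conformal restriction systems, forcing a small loop to be an ellipse produces the stress-energy tensor, and forcing it to be a hypotrochoid produces higher Virasoro descendants.

We consider the converse question: what does conformal symmetry say about the shapes that actually occur? Large critical clusters and ring polymers are elongated. The standard measure of this elongation is the asphericity $\Delta$ \cite{AN,RG}, a universal number equal to $0$ for a disk and to $1$ for a rod. For percolation clusters and self-avoiding polygons it has been estimated since the 1980s, but to our knowledge no exact value has been proposed. One difficulty is that $\Delta$ is defined at fixed mass, a constraint that breaks conformal invariance. In field theory it is an integrated four-point function of a massive theory.

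We show that $\Delta$ is nevertheless determined by conformal restriction. If the central charge is zero, then
\begin{equation}\label{main}
\Delta=\frac{d^2}{(d+1)(d+2)},
\end{equation}
where $d$ is the fractal dimension. At other central charges there is one more term, which involves the capacity of the set and the ellipse that approximates it from far away. The proof uses the conformal derivatives along $(z-a)^2$ and $(z-a)^3$, where $a$ is a center of the set itself. Scale invariance accounts for the resulting change of mass, and at order four the identities close.

For critical site percolation on the triangular lattice, (\ref{main}) becomes a theorem about lattice clusters of $n$ sites as $n\to\infty$. Conditioning on the exact size requires a local limit theorem, which we prove.

Section \ref{sectContext} recalls the shape parameters, the scaling limits and earlier work. Section \ref{sectResults} states the results, and Section \ref{sectAnalysis} discusses them. Section \ref{sectCRE} defines conformal restriction ensembles and gives the examples. The proofs are in Section \ref{sectProofs}, and Section \ref{sectConclusion} concludes.

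\section{Context}\label{sectContext}

\subsection{Shape parameters}

Let $X=(K,\nu)$, where $K\subset\C$ is compact, connected and not a point, and $\nu$ is a finite nonzero measure on $K$. The mass of $X$ is $L=\nu(K)$. We write $\bra\cdot\ket$ for the average over $z$ with respect to $\nu/L$. The center of mass and the central moments are
\begin{equation}
z_0=\bra z\ket,\qquad m_{ab}=\big\bra (z-z_0)^a(\bar z-\bar z_0)^b\big\ket .
\end{equation}
If $\lambda_1,\lambda_2$ are the eigenvalues of the covariance matrix of $\nu/L$, then $\lambda_1+\lambda_2=m_{11}$ is the squared radius of gyration, and $|\lambda_1-\lambda_2|=|m_{20}|$. For a random $X$ of fixed mass, the {\em asphericity} is
\begin{equation}
\Delta=\frac{\E\big[(\lambda_1-\lambda_2)^2\big]}{\E\big[(\lambda_1+\lambda_2)^2\big]}
=\frac{\E\big[|m_{20}|^2\big]}{\E\big[m_{11}^2\big]} .
\end{equation}

We also use parameters that depend on $K$ alone. Let $H$ be the area of its convex hull and $R$ its logarithmic capacity. Let
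\begin{equation}\label{f}
f(\zeta)=\zeta+b_0+b_1\zeta^{-1}+\cdots
\end{equation}
map $\{|\zeta|>R\}$ conformally onto the unbounded component of $\C\setminus K$. The capacity is comparable to the diameter. By the area theorem $|b_1|\le R^2$, with equality only for a segment.

A quantity has {\em degree} (or order) $q$ if a dilation by $\lambda>0$ multiplies it by $\lambda^q$. Thus $m_{ab}$ has degree $a+b$, $R$ has degree $1$, and $b_1$ and $H$ have degree $2$.

\subsection{Scaling limits}

The open clusters of critical site percolation on the triangular lattice have a scaling limit, jointly with their normalized counting measures \cite{GPS,CCK}. The limiting measures have dimension $d=91/48$.

For $\kappa\in(0,8)$, Zhan \cite{Z1} constructed the SLE$_\kappa$ loop measure. Its loops carry their Minkowski content, or natural length \cite{LR}. The dimension and the central charge are
\begin{equation}\label{dc}
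d=1+\frac\kappa8,\qquad c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}.
\end{equation}
For $\kappa\in(8/3,8)$ this measure is a multiple of the loop intensity of full-plane CLE$_\kappa$ \cite{ACSW}, so that $\kappa=6$ describes percolation hulls. For $\kappa=8/3$ it is Werner's measure on self-avoiding loops \cite{W}. This is the measure on outer boundaries of Brownian loops, and it is the conjectured scaling limit of self-avoiding polygons.

\subsection{Relevant previous results}

The asphericity is known exactly for Gaussian chains and rings \cite{RG,DE}. For the planar Brownian loop it is $1/3$. The anisotropy of percolation clusters was observed in \cite{FVM}, and was then studied by $\ep$-expansion \cite{AS} and by simulation \cite{QY}. For numerical work on self-avoiding polygons, see \cite{CF}.

The idea that conformal invariance constrains geometric moments at fixed length goes back to Cardy and Saleur \cite{CS} and to Cardy \cite{C}. They derived relations between moments of order two from field-theoretic sum rules.

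The identification of the stress-energy tensor through conformal restriction is due to Doyon, Riva and Cardy \cite{DRC}, and we use conformal derivatives as in \cite{Dcalc,D}. Integration by parts for SLE loop measures was developed by Chavez and Pickrell \cite{CP}, by Baverez and Jego \cite{BJ}, and by Gordina, Qian and Wang \cite{GQW}. Those works treat the coefficients of conformal maps, with the scale set by a conformal radius. Here the scale is set by the mass, and the main observables are the moments of the mass distribution.

\section{Results}\label{sectResults}

Conformal restriction ensembles are defined in Section \ref{sectCRE}. They include the scaling limit of percolation clusters ($d=91/48$, $c=0$), the Brownian loop measure ($d=2$, $c=0$), and the SLE$_\kappa$ loop measures for all $\kappa\in(0,8)$. Each ensemble determines a probability law on sets of mass $L=1$, up to translation. We write $\E$ for its expectation.

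\subsection{Orders two and four}

\begin{theorem}\label{theoShape}
In every conformal restriction ensemble of dimension $d$ and central charge $c$,
\begin{align}
\E\big[R^2\big]&=\frac1\pi\,\E\big[H\big]=d\;\E\big[m_{11}\big],\label{res2}\\
\E\big[m_{22}\big]&=\E\big[|m_{20}|^2\big]+\frac{2d}{d+1}\,\E\big[m_{11}^2\big],\label{res4a}\\
\E\big[|m_{20}|^2\big]&=\frac{d^2}{(d+1)(d+2)}\,\E\big[m_{11}^2\big]
+\frac{c}{18(d+2)^2}\,\E\Big[R^4+\frac c2|b_1|^2\Big].\label{res4b}
\end{align}
In particular, (\ref{main}) holds if $c=0$.
\end{theorem}

If $c\ge-2$, the last expectation in (\ref{res4b}) is positive for SLE loops, by the area theorem. Hence for $\kappa\in[2,8)$, and so for every CLE, the difference between the two sides of (\ref{main}) has the sign of $c$.

\subsection{Percolation clusters of given size}

Let $\cC$ be the open cluster of the origin in critical site percolation on the triangular lattice. We regard it as a union of hexagons, with the counting measure on its sites. Let $\E_n$ be the expectation conditional on $|\cC|=n$.

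\begin{theorem}\label{theoLattice}
The sequence $\PP(|\cC|=n)$ is regularly varying with index $-96/91$. Further, there are $\rho_n\to\infty$ such that for every product $P$ of factors $m_{ab}$, $R$ and $H$, of total degree $q$,
\begin{equation}\label{latticeconv}
\lim_{n\to\infty}\rho_n^{-q}\,\E_n[P]=\E[P],
\end{equation}
where $\E$ refers to the ensemble of percolation clusters. In particular,
\begin{equation}\label{latticevalues}
\lim_{n\to\infty}\frac{\E_n\big[(\lambda_1-\lambda_2)^2\big]}{\E_n\big[(\lambda_1+\lambda_2)^2\big]}=\frac{8281}{25993},
\qquad
\lim_{n\to\infty}\frac{\E_n[H]}{\E_n[m_{11}]}=\frac{91\pi}{48}.
\end{equation}
\end{theorem}

The exponent of the tail $\PP(|\cC|\ge n)$ is a known consequence of the one-arm exponent \cite{LSW1} and of Kesten's estimates \cite{K}. The first statement of the theorem is its pointwise version.

\subsection{All orders}

Write $[t^q]$ for the coefficient of $t^q$ in a Taylor expansion. We give order $2$ to the Gauss curvature ${\cal K}$ and order $1$ to each covariant derivative.

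\begin{theorem}\label{theoAll}
Let $c=0$, $N\ge2$ and $s=(2-2N)/d$. There is a scalar polynomial $Q_N$ of order $2N$ in ${\cal K}$ and its covariant derivatives with the following property. For every smooth $w:\C\to(0,\infty)$ equal to $1$ outside a compact set,
\begin{equation}\label{heat}
\int d^2x\;[t^{2N}]\,\E\Big[\big\bra w(x+t(z-z_0))\big\ket^{s}\Big]=\int Q_N\,dA,
\end{equation}
where the right-hand side is evaluated in the metric $w^{2/d}|dx|^2$. This functional of $w$ determines the expectation of every polynomial of degree $2N$ in the $m_{ab}$, by linear formulas that depend only on $d$.
\end{theorem}

Thus the number of free constants among the moments of order $2N$ is at most the number of independent curvature integrals of that order. At order four there is one, $\int{\cal K}^2dA$, which explains (\ref{main}). At order six there are two, $\int{\cal K}^3dA$ and $\int|\nabla{\cal K}|^2dA$. One of the resulting relations does not even involve $d$:
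\begin{equation}\label{res6}
\E\big[m_{33}\big]=9\,\E\big[m_{11}|m_{20}|^2\big]+\E\big[|m_{30}|^2\big]\qquad(c=0).
\end{equation}

\section{Analysis and discussion}\label{sectAnalysis}

\subsection{Values at zero central charge}

Let $S=2m_{22}+4m_{11}^2+2|m_{20}|^2$. This is the average of $|z-z'|^4$ over two independent points of the set. For $c=0$, Theorem \ref{theoShape} gives the following ratios.

\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{lcccc}
\hline
ensemble & $d$ & $\Delta$ & $\E[m_{22}]/\E[m_{11}^2]$ & $\E[S]/\E[m_{11}^2]$\\
\hline
general & $d$ & $\frac{d^2}{(d+1)(d+2)}$ & $\frac{d(3d+4)}{(d+1)(d+2)}$ & $\frac{4(3d+2)}{d+2}$\\
self-avoiding loops & $\frac43$ & $\frac8{35}\approx0.2286$ & $\frac{48}{35}$ & $\frac{36}5$\\
percolation hulls & $\frac74$ & $\frac{49}{165}\approx0.2970$ & $\frac{259}{165}$ & $\frac{116}{15}$\\
percolation clusters & $\frac{91}{48}$ & $\frac{8281}{25993}\approx0.3186$ & $\frac{42315}{25993}$ & $\frac{1476}{187}$\\
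Brownian loops & $2$ & $\frac13$ & $\frac53$ & $8$\\
\hline
\end{tabular}
\end{center}

The value $\Delta=1/3$ is the known Gaussian one. For the Brownian loop of unit duration $\E[m_{11}]=1/6$, so (\ref{res2}) also returns Goldman's mean area $\pi/3$ for the convex hull \cite{G}. For percolation clusters, the simulations of \cite{QY} gave a value close to $0.325$.

The last column shows that the pair correlation function determines the variance of the squared radius of gyration, which is a priori a four-point quantity.

\subsection{Relation to the stress-energy tensor}

The following interpretation is not used in the proofs. For the ellipses of \cite{D}, the map (\ref{f}) is $\zeta+b_0+u^2/\zeta$. So $b_1=u^2$ is the variable whose coefficient is the stress-energy tensor $T$. In CFT, a small hole of general shape contributes the identity descendants
\[
{\bf 1}+b_1T+\bar b_1\bar T+\Big(|b_1|^2+\frac2cR^4\Big)T\bar T+\cdots .
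\]
The last term of (\ref{res4b}) is therefore proportional to the mean coefficient of $T\bar T$, multiplied by the norm $(c/2)^2$ of that field. Thus the one departure from (\ref{main}) comes from the lowest identity descendant that mixes the two chiralities.

\section{Conformal restriction ensembles}\label{sectCRE}

\subsection{Definition}

Fix $d>0$. A map $g$, univalent near $K$, acts on $X=(K,\nu)$ by
\[
g\cdot X=\big(g(K),\,g_*(|g'|^d\nu)\big).
\]
Let $\Lambda^*(K,K')$ be the renormalized mass of Brownian loops that meet both $K$ and $K'$ \cite{FL}, with the loop measure normalized as in \cite{LW}. It plays no role when $c=0$.

\begin{defi}\label{defCRE}
A conformal restriction ensemble of dimension $d$ and central charge $c\in\mathbb{R}$ is a nonzero $\sigma$-finite measure $\mu$ on pairs $X=(K,\nu)$ with the following properties.
\begin{enumerate}
\item {\bf Similarity invariance.} The measure $\mu$ is invariant under the maps $z\mapsto\alpha z+\beta$, $\alpha\ne0$. We write $\mu=\hat\mu\otimes d^2z_0$, where $\hat\mu$ is a measure on pairs modulo translation.
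\item {\bf Restriction.} For a bounded Jordan domain $D$, let
$\mu_D={\bf 1}_{K\subset D}\,e^{\frac c2\Lambda^*(K,\p D)}\mu$.
If $D$ is a square and $g$ is univalent near its closure, then $g\cdot\mu_D=\mu_{g(D)}$.
\item {\bf Moments.} For every $q\ge0$, $\int_{1\le L\le2}R^q\,d\hat\mu<\infty$.
\end{enumerate}
\end{defi}

By Points 1 and 3, the mass $L$ has a density $B\ell^{-1-2/d}$ under $\hat\mu$, with $0<B<\infty$. The pair obtained by dilating $X$ to unit mass is independent of $L$. Its law defines the expectation $\E$.

\subsection{Examples}\label{ssectExamples}

{\em Brownian loops.} Take the trace of the loop and its occupation measure. Points 1 and 2 hold with $d=2$ and $c=0$ by \cite{LW}. The law at unit mass is the Brownian bridge, so Point 3 holds.

\medskip
\noindent{\em Percolation clusters.} Let $\pi(r)$ be the probability of an open path from a given site to distance $r$, and let
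\[
M(r)=r^2\pi(r).
\]
Divide lengths by $\rho$ and counting measures by $M(\rho)$. Camia, Conijn and Kiss \cite{CCK}, building on \cite{GPS}, prove the following. As $\rho\to\infty$, the collection of clusters and their measures converges in law, for the Hausdorff and weak topologies. If $g$ is univalent near a closed square, it maps the limiting collection in the square to a copy of the collection in the image, the measures transforming with $d=91/48$.

Let $\mu$ be the intensity of the limiting clusters of positive mass. Points 1 and 2 then hold with $c=0$. Point 3 is proved in Subsection \ref{ssectLattice}.

\medskip
\noindent{\em SLE loops.} Take the trace and its Minkowski content, with $d$ and $c$ as in (\ref{dc}). Points 1 and 2, including the covariance of the content, are proved in \cite[Sects 2, 4, 5]{Z1}. For Point 3 we use the rooted measure $\mu_0$ of \cite[Thms 4.1, 4.2]{Z1}. It is $L\hat\mu$ with a root sampled from $\nu/L$, and it satisfies $\mu_0(L\ge1)<\infty$.

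Follow the loop from its root until its capacity is $e^u$. By the Markov property and the decomposition in \cite[Thm 4.1]{Z1}, the law of this arc under $\mu_0$ has density
\[
{\rm const}\cdot e^{(d-2)u}\,\sin^{1-8/\kappa}(\theta/2)
\]
with respect to whole-plane SLE$_\kappa(2)$. This is the reciprocal of the Green function at infinity of the remaining chordal curve, and $\theta\in(0,2\pi)$ is the harmonic angle between the tip and the root. Under SLE$_\kappa(2)$, the angle $\theta$ has density proportional to $\sin^{8/\kappa}(\theta/2)$. So the displayed density is bounded in $L^p$ for some $p>1$, uniformly in $u\ge0$.

The probability that whole-plane SLE$_\kappa(2)$ reaches capacity $e^u$ with content at most $2$ decays faster than any power of $e^u$ \cite{Z2,HY}. By H\"older's inequality so does $\mu_0(R>e^u,\,L\le2)$. This proves Point 3.

\section{Proofs}\label{sectProofs}

\subsection{Conformal derivatives}

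For a polynomial $v$ and a small complex number $t$, put $g_t={\rm id}+tv$. The holomorphic and antiholomorphic conformal derivatives of a function $F$ are
\[
\delta_vF(X)=\frac{\p}{\p t}F(g_t\cdot X)\Big|_{t=0},\qquad
\bar\delta_vF(X)=\frac{\p}{\p\bar t}F(g_t\cdot X)\Big|_{t=0}.
\]
We first record the derivatives of the shape parameters.

\medskip
\noindent{\em Mass moments.} For smooth $\phi$, the definition of the action gives
\[
\delta_v\int\phi\,d\nu=\int\Big(v\,\p\phi+\frac d2v'\phi\Big)d\nu .
\]
For $v=(z-z_0)^n$, with $z_0$ held fixed in $v$, it follows that
\begin{gather}
\delta_v\log L=\frac{nd}2m_{n-1,0},\qquad
\delta_vz_0=\Big(1+\frac{nd}2\Big)m_{n0},\qquad
\delta_v\bar z_0=\frac{nd}2m_{n-1,1},\label{varL}\\
\delta_vm_{ab}=\Big(a+\frac{nd}2\Big)m_{a+n-1,b}-m_{ab}\,\delta_v\log L
-a\,m_{a-1,b}\,\delta_vz_0-b\,m_{a,b-1}\,\delta_v\bar z_0 .\label{varm}
\end{gather}
Recall that $m_{10}=m_{01}=0$.

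\medskip
\noindent{\em The exterior map.} Let $f_t$ be the map (\ref{f}) of $g_t(K)$, and write $v\circ f/f'=\sum_jv_j\zeta^{j+1}$. The map $f_t^{-1}\circ g_t\circ f$ sends a circle to a circle and extends across it by reflection. The classical variational formula \cite{DS} states that
\begin{equation}\label{circlemap}
f_t^{-1}\circ g_t\circ f(\zeta)=\zeta+tv_0\zeta
+\sum_{j\ge1}\big(tv_j\zeta^{j+1}-\overline{tv_j}\,R^{2j}\zeta^{1-j}\big)+O(t^2).
\end{equation}
Equivalently, $\delta_v\log R=v_0/2$ and
\[
\delta_vf=f'\sum_{j\le-1}v_j\zeta^{j+1},\qquad
\bar\delta_vf=f'\sum_{j\ge1}\bar v_jR^{2j}\zeta^{1-j}.
\]
For $v=(z-b_0)^2$ we have $v\circ f/f'=\zeta^2+3b_1+O(1/\zeta)$. For $v=(z-b_0)^3$ we have $v\circ f/f'=\zeta^3+O(\zeta)$. Hence
\begin{equation}\label{varb}
\delta_{(z-b_0)^2}\,b_0=3b_1,\quad
\delta_{(z-b_0)^2}\,\bar b_1=0,\quad
\delta_{(z-b_0)^3}\,\bar b_1=R^4,\quad
\delta_{(z-a)^2}\,\bar b_0=R^2,
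\end{equation}
the last for every $a\in\C$.

\medskip
\noindent{\em The convex hull.} Let $\sigma(\theta)=\max_{z\in K}\re\big((z-z_0)e^{-i\theta}\big)$ be the support function. The Steiner point is
\[
p=z_0+\frac1\pi\int_0^{2\pi}\sigma(\theta)e^{i\theta}d\theta .
\]
It is unchanged if $z_0$ is replaced by any other origin in these two formulas. For almost every $\theta$ the maximum is attained only at $z_0+(\sigma+i\sigma')e^{i\theta}$. Therefore
\begin{equation}\label{varp}
\delta_{(z-z_0)^2}\,\bar p=\frac1{2\pi}\int_0^{2\pi}(\sigma+i\sigma')^2d\theta
=\frac1{2\pi}\int_0^{2\pi}(\sigma^2-\sigma'^2)\,d\theta=\frac H\pi .
\end{equation}

The same variational formulas apply along the path $t\mapsto g_t\cdot X$. They show that $\log L$, $z_0$, $m_{ab}$, $R$, $b_0$, $b_1$ and $p$ change by $O(|t|)$, uniformly for $K$ in a bounded set.

The next lemma is needed only for $c\neq0$. It is a case of the variational formula for the Brownian loop measure in \cite{BJ,GQW}. We give the short derivation in order to cover general $K$.

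\begin{lemma}\label{lemAnomaly}
If $v$ has degree at most three, then uniformly for $K$ in a compact subset of a square $D$,
\[
\Lambda^*\big(g_t(K),\p g_t(D)\big)-\Lambda^*(K,\p D)=-\frac13\re\big(t\,v'''\,b_1\big)+O(t^2).
\]
\end{lemma}

\proof
Suppose first that $K$ is a simple arc. Grow it from one endpoint, parametrized by the logarithm $u$ of its capacity, and let $\zeta_u=e^{u+iW_u}$ be the preimage of the tip. Let $h_u$ be the circle map (\ref{circlemap}) of the arc at time $u$, written in angular coordinates.

Decompose the Brownian loops into bubbles attached at the tip \cite{LW}, and use the Schwarzian formula for the bubble measure \cite{LSW2}. The left-hand side then equals (compare \cite[Sect 3]{Z1})
\[
\frac13\int_{-\infty}^{\log R}\Big(\{h_u,W_u\}+\frac{h_u'(W_u)^2-1}2\Big)du ,
\]
where $\{\cdot,\cdot\}$ is the Schwarzian derivative. By (\ref{circlemap}), to first order in $t$,
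\[
h_u(\theta)=\theta+{\rm const}+2\im\sum_{j\ge1}tv_je^{j(u+i\theta)} .
\]
Here $v_2=v'''/6$ and $v_j=0$ for $j>2$. So the integrand is $-2\re(tv'''\zeta_u^2)+O(t^2e^{2u})$. Loewner's equation gives $db_1=2\zeta_u^2\,du$, and the claim follows for arcs.

A general $K$ is approximated by the arcs obtained by removing a short piece from the curves $f(\{|\zeta|=R'\})$, with $R'\downarrow R$. Both $\Lambda^*$ and $b_1$ converge, and the error term is uniform.
\eproof

We can now prove the Ward identity at fixed mass. Let the center $z_*$ be either $z_0$ or $b_0$. Write $\delta_n$ for $\delta_{(z-a)^n}$, with $a$ set equal to $z_*$ after the differentiation.

\begin{lemma}\label{lemWard}
Let $n\in\{2,3\}$. Let $G$ be a polynomial of degree $q+1-n$ in the $m_{ab}$, $b_1$, $b_0-z_0$, $p-z_0$ and their conjugates. Then
\begin{equation}\label{Ward}
\E\Big[\delta_nG+G\Big(\frac{2-q}d\,\delta_n\log L-n\,\delta_{n-1}z_*+\frac c2\,b_1{\bf 1}_{n=3}\Big)\Big]=0 .
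\end{equation}
\end{lemma}

\proof
Let $\Psi$ be a smooth function of the shape parameters. Suppose it vanishes unless $K$ lies in a fixed bounded set and $L$ lies in a fixed compact subset of $(0,\infty)$. Its support has finite $\mu$-measure by Points 1 and 3. For a large square $D$ and small $t$, Point 2 gives
\[
\int_{K\subset D}\Psi(g_t\cdot X)\,
e^{-\frac c2\left[\Lambda^*(g_t(K),\p g_t(D))-\Lambda^*(K,\p D)\right]}\,d\mu=\int\Psi\,d\mu .
\]
The difference quotients in $t$ are bounded. By Lemma \ref{lemAnomaly} and dominated convergence, for $v$ of degree at most three,
\begin{equation}\label{Ward0}
\int\Big(\delta_v\Psi+\frac c{12}v'''b_1\Psi\Big)d\mu=0 .
\end{equation}

We next remove the translations. Let $F=\varphi(L)\psi(R/R_0)G$, where $\varphi\in C_c^\infty(0,\infty)$, and $\psi$ is smooth, compactly supported and equal to $1$ near $0$. Let $\chi\in C_c^\infty(\C)$ have integral $1$. Apply (\ref{Ward0}) with
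\[
v=z^j,\qquad\Psi=\binom nj(-z_*)^{n-j}\chi(z_*)F,
\]
and sum over $0\le j\le n$. The derivatives of the factors $(-z_*)^{n-j}$ add up to $-n\chi F\,\delta_{n-1}z_*$. The derivatives of $\chi(z_*)$ add up to $F(\p\chi\,\delta_nz_*+\bar\p\chi\,\delta_n\bar z_*)$. This last expression has integral zero over translations, because $F$, $\delta_nz_*$ and $\delta_n\bar z_*$ are translation invariant. We obtain
\[
\int\Big(\delta_nF-nF\,\delta_{n-1}z_*+\frac c2\,b_1F\,{\bf 1}_{n=3}\Big)d\hat\mu=0 .
\]
Every term is $O(R^q)$, uniformly in $R_0$. By Point 3 we may let $R_0\to\infty$ and take $F=\varphi(L)G$.

Finally we fix the mass. Each term is now $\varphi(L)$ or $L\varphi'(L)$ times a quantity of degree $q$. Given $L=\ell$, the mean of such a quantity is $\ell^{q/d}$ times its mean at unit mass. Since $L$ has density $B\ell^{-1-2/d}$ and
\[
\int_0^\infty\ell\varphi'(\ell)\,\ell^{(q-2)/d-1}d\ell=\frac{2-q}d\int_0^\infty\varphi(\ell)\,\ell^{(q-2)/d-1}d\ell ,
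\]
we obtain (\ref{Ward}).
\eproof

\subsection{Proofs of the continuum results}

\noindent{\em Proof of Theorem \ref{theoShape}.}
Take first $z_*=z_0$ and $n=2$. Then $\delta_2\log L=\delta_1z_0=0$, so (\ref{Ward}) reads $\E[\delta_2G]=0$. By (\ref{varL}), (\ref{varb}) and (\ref{varp}),
\[
\delta_2(\bar b_0-\bar z_0)=R^2-d\,m_{11},\qquad
\delta_2(\bar p-\bar z_0)=H/\pi-d\,m_{11}.
\]
This proves (\ref{res2}). By (\ref{varm}),
\[
\delta_2m_{12}=(1+d)\big(m_{22}-|m_{20}|^2\big)-2d\,m_{11}^2 ,
\]
which proves (\ref{res4a}).

Next take $z_*=z_0$, $n=3$ and $G=m_{02}$, so that $q=4$. We have
\[
\delta_3m_{02}=\frac{3d}2\big(m_{22}-|m_{20}|^2\big),\qquad
\delta_3\log L=\frac{3d}2m_{20},\qquad
\delta_2z_0=(1+d)m_{20}.
\]
Inserting these in (\ref{Ward}) and using (\ref{res4a}) gives
\begin{equation}\label{step1}
3(d+2)\,\E\big[|m_{20}|^2\big]=\frac{3d^2}{d+1}\,\E\big[m_{11}^2\big]+\frac c2\,\E\big[b_1m_{02}\big].
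\end{equation}
For $c=0$ this is (\ref{main}).

To evaluate the last term, take $z_*=b_0$ and put $y=b_0-z_0$. Expanding $(z-b_0)^n$ in powers of $z-z_0$, we find from (\ref{varL})
\[
\delta_2\log L=-d\,y,\qquad
\delta_2z_0=(1+d)m_{20}+y^2,\qquad
\delta_3\log L=\frac{3d}2\big(m_{20}+y^2\big).
\]
Also $\delta_1b_0=0$. With (\ref{varb}), the cases $n=2$, $G=y\bar b_1$ and $n=3$, $G=\bar b_1$ of (\ref{Ward}) are
\begin{align*}
\E\big[(3b_1+y^2)\bar b_1\big]&=(1+d)\,\E\big[m_{20}\bar b_1\big],\\
\E\Big[R^4+\frac c2|b_1|^2\Big]&=3\,\E\big[(m_{20}+3b_1+y^2)\bar b_1\big].
\end{align*}
Hence $3(d+2)\,\E[m_{20}\bar b_1]=\E[R^4+\frac c2|b_1|^2]$. This is real, so $\E[m_{20}\bar b_1]=\E[b_1m_{02}]$. Substituting in (\ref{step1}) gives (\ref{res4b}).
\eproof

\noindent{\em Proof of (\ref{res6}).}
Take $z_*=z_0$. Apply (\ref{Ward}) with $n=2$ to $m_{03}m_{20}$ and to $m_{23}$, and with $n=3$ to $m_{11}m_{02}$. This gives
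\begin{align*}
d\,\E[m_{13}m_{20}]+(2+d)\,\E\big[|m_{30}|^2\big]&=3d\,\E\big[m_{11}|m_{20}|^2\big],\\
(2+2d)\,\E[m_{13}m_{20}]+3d\,\E[m_{22}m_{11}]&=(2+d)\,\E[m_{33}],\\
(2+3d)\,\E[m_{31}m_{02}]+3d\,\E[m_{22}m_{11}]&=(18+12d)\,\E\big[m_{11}|m_{20}|^2\big].
\end{align*}
The first line shows that $\E[m_{13}m_{20}]$ is real, hence equal to $\E[m_{31}m_{02}]$. Adding the first two lines and subtracting the third gives (\ref{res6}).
\eproof

\noindent{\em Proof of Theorem \ref{theoAll}.}
The argument is modeled on the locality of heat kernel coefficients \cite{MS}. Let $L_w=\int w\,d\nu$ be the mass in the metric $w^{2/d}|dx|^2$. For $\chi\in C_c^\infty(\C)$ and $\varphi\in C_c^\infty(0,\infty)$, put
\[
I(\ep)=\int d\mu\;\varphi\big(\ep^{-d}L_w\big)\,\frac1{L_w}\int\chi w\,d\nu .
\]
For a set of unit mass and a point $z'$ of it, let $W(t)=\bra w(x+t(z-z'))\ket$. Let $\E'$ denote $\E$ together with the average over $z'$ with respect to $\nu$. Placing $z'$ at $x$ and using Point 1,
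\[
I(\ep)=B\ep^{-2}\int d^2x\,\chi(x)w(x)\int_0^\infty d\ell\,\ell^{-1-2/d}\;
\E'\left[\frac{\varphi\big(\ell\,W(\ep\ell^{1/d})\big)}{W(\ep\ell^{1/d})}\right].
\]
The function $W$ is bounded above and below, so $\ell$ stays in a compact set. Its $q$th derivative is $O(R^q)$. By Point 3 we may therefore expand in $\ep$ to all orders. Integrating over $\ell$ gives
\begin{equation}\label{expansion}
I(\ep)\sim B\sum_{q\ge0}\ep^{q-2}\int_0^\infty\varphi(\ell)\,\ell^{(q-2)/d-1}d\ell\int\chi\,P_q\,d^2x ,
\end{equation}
where $P_q(x)=w(x)\,[t^q]\,\E'\big[W(t)^{(2-q)/d-1}\big]$. This is $w^{(2-q)/d}$ times a polynomial in the derivatives of $\log w$ at $x$, with $q$ derivatives in each term.

Let $\chi$ be supported in a small square, and let $g$ be univalent near that square. By Point 3, sets that leave the square contribute less than any power of $\ep$. By Point 2 with $c=0$, the expansion (\ref{expansion}) is then unchanged when $\chi$ and the metric are transported by $g$. Since $\chi$ is arbitrary, $w^{-2/d}P_q$ is a scalar invariant of the metric.

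Choose a holomorphic coordinate in which $\log w$ and its pure derivatives $\p^a\log w$, $a\le q$, vanish at $x$. We have ${\cal K}=-\frac4dw^{-2/d}\p\bar\p\log w$. By induction on the order, the mixed derivatives of $\log w$ at $x$ are then polynomials in ${\cal K}$ and its covariant derivatives. So $Q_N=w^{-2/d}P_{2N}$ is such a polynomial, of order $2N$.

In $\int P_{2N}\,d^2x$, replace $x$ by $x+t(z'-z_0)$ before extracting the coefficient of $t^{2N}$, and then average over $z'$. This gives the left-hand side of (\ref{heat}).

For the last assertion, write $w=1+\phi$. By Fourier transformation, the term of degree $j$ in $\phi$ in (\ref{heat}) determines the part of degree $2N$ of
\[
s(s-1)\cdots(s-j+1)\;\E\prod_{i=1}^j\big\bra e^{i\xi_i\cdot z}\big\ket
\qquad\mbox{on }\xi_1+\cdots+\xi_j=0 .
\]
The prefactor is nonzero because $s<0$. Differentiating in the $\xi_i$ gives the mean of every translation-invariant polynomial of degree $2N$ in $j$ independent points of the set. For $j$ large, these means include the expectations of all polynomials of degree $2N$ in the $m_{ab}$.
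\eproof

\subsection{Proof of the lattice result}\label{ssectLattice}

In this subsection $C$ and $\gamma$ denote positive constants that may change from line to line, and ${\bf E}$ is the percolation expectation. Besides the Russo-Seymour-Welsh (RSW), FKG and BK inequalities, we use two standard estimates \cite{K,BCKS}. First,
\begin{equation}\label{Mgrowth}
\gamma\,T/r\le M(T)/M(r)\le C\,(T/r)^2\qquad(T\ge r\ge1).
\end{equation}
Second, let $V$ be the number of sites in a box of side $O(r)$ that have an open path to distance $r$. Then
\begin{equation}\label{Vmoments}
{\bf E}[V^j]\le C_j\,M(r)^j\qquad(j\ge1).
\end{equation}

Fix a product $P$ of degree $q$ as in Theorem \ref{theoLattice}. For a large enough integer $k\ge4$,
\begin{equation}\label{polyform}
|\cC|^kP(\cC)=G(\cC)\sum_{x_1,\ldots,x_k\in\cC}\Pi(x_1,\ldots,x_k),
\end{equation}
where $G$ is a monomial in $R$ and $H$, and $\Pi$ is a translation-invariant polynomial. Put
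\[
g_P(n)=\frac1n\,{\bf E}\big[P(\cC);\,|\cC|=n\big],\qquad
Z(h)=\sum_{n\ge1}n^kg_P(n)e^{-hn}.
\]
Thus $Z(h)$ is the mean, per site, of the sum of $|\cC|^kP(\cC)e^{-h|\cC|}$ over all open clusters. Let $Z_T(h)$ be the contribution of the clusters with diameter in $[T,2T)$.

The key estimate is that large clusters are suppressed even when $h$ is nearly imaginary. We use the conditional independence of the regions inside outermost open circuits, as van den Berg and Conijn did in their study of gaps between cluster sizes \cite{vdBC}.

\begin{lemma}\label{lemDecay}
For $0<\re h\le1$ and $|\im h|\le\pi$ there is an $r\ge1$, with $\gamma\le|h|M(r)\le C$, such that for all $T\ge1$,
\[
|Z_T(h)|\le C\,T^{q-2}M(T)^k\,e^{-\gamma T/r}.
\]
\end{lemma}

\proof
We compute $Z_T$ by summing over the clusters of diameter in $[T,2T)$ whose lexicographically first site lies in a fixed box of side $T$, and dividing by the number of sites in the box. Let $V$ be the total size of these clusters. It satisfies (\ref{Vmoments}) at scale $T$, so
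\[
|Z_T(h)|\le CT^{q-2}\,{\bf E}[V^k]\le CT^{q-2}M(T)^k .
\]
This is enough when $T/r$ is bounded. We assume from now on that $T/r$ is large.

\smallskip
\noindent{\em Good squares.}
Let $r\ge r_0$, where $r_0$ is a large constant, and tile the plane by squares of side $10r$. In a square $Q$, consider the concentric square annulus with radii $2r$ and $4r$. Let $O_Q$ be the outermost open circuit around this annulus, if there is one. Let $Y_Q$ be the number of sites inside $O_Q$ that are connected to it.

Let $\cF$ be generated by the circuits $O_Q$ and by the states of all sites not strictly inside them. Given $\cF$, the interiors of the circuits are independent critical percolations. Call $Q$ {\em good} if $O_Q$ exists and
\[
{\bf E}\big[Y_Q^4\,\big|\,O_Q\big]\le C_0M(r)^4 .
\]
By (\ref{Vmoments}) and Markov's inequality, the probability that $O_Q$ exists and $Q$ is not good is at most $C/C_0$.

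\smallskip
\noindent{\em Large clusters contain many good circuits.}
Let $J(\cC)$ be the number of good squares with $O_Q\subset\cC$. Let $J$ be its minimum over the clusters in our sum. We claim that if $C_0$ is large, then for each $\beta<1$,
\begin{equation}\label{manygood}
{\bf E}\big[\beta^{J};\,V>0\big]\le C e^{-\gamma T/r}.
\end{equation}

Each of these clusters crosses one of a bounded number of rectangles with sides of order $T$. Fix such a rectangle, and suppose that the crossing is from left to right. Let $\Gamma_1$ be the lowest open crossing, $\Gamma_2$ the lowest one strictly above $\Gamma_1$, and so on. Every crossing cluster contains some $\Gamma_i$. By RSW and BK, $\Gamma_i$ exists with probability at most $e^{-\gamma i}$. Given $\Gamma_i$, the sites above it in the vertical strip spanned by the rectangle are unconditioned.

Choose $\gamma T/r$ vertical substrips of width $30r$, at distance at least $500r$ from each other and from the sides of the rectangle. In each, let $x$ be a highest site of $\Gamma_i$. There is a square $Q$ of the tiling that lies in the substrip, above $x$, and within distance $60r$ of $x$.

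Consider the event that there are three open paths: a circuit around the annulus of $Q$, a circuit around $x$ between distances $100r$ and $200r$, and a path from the center square of $Q$ to distance $200r$ from $x$. Here the center square is the one of radius $r$. In unconditioned percolation this event has probability at least $\gamma$, by RSW and FKG. For large $C_0$, the same holds if we also require $Q$ to be good.

The second circuit meets $\Gamma_i$. So there is an open path from $O_Q$ to $\Gamma_i$, and up to its first meeting with $\Gamma_i$ it uses only sites above $\Gamma_i$. Hence, given $\Gamma_i$, each substrip provides a good circuit connected to $\Gamma_i$ with probability at least $\gamma$. Different substrips use disjoint sets of sites, so these trials are independent. Summing over $i$ and over the rectangles proves (\ref{manygood}).

\smallskip
\noindent{\em Each good square gives a cancellation.}
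Fix a good square and condition on $\cF$. Let $A$ be the event that there is an open crossing from radius $r$ to radius $2r$. By RSW, $\PP(A)\le1-\gamma$. A site $x$ of the center square is connected to $O_Q$ with probability at least $\pi(10r)$, and this connection implies $A$. Its covariance with ${\bf 1}_A$ is therefore at least $\gamma\pi(r)$. For the other sites the covariance is nonnegative, by FKG. Thus ${\rm Cov}(Y_Q,{\bf 1}_A)\ge\gamma M(r)$, and so ${\rm Var}(Y_Q)\ge\gamma M(r)^2$.

Let $Y'$ be a conditionally independent copy of $Y=Y_Q$. The bounds on the variance and on the fourth moment imply that
\[
\gamma M(r)\le|Y-Y'|\le C_1M(r)
\]
with probability at least $\gamma$. If $|h|\le1/(C_1M(r_0))$, use (\ref{Mgrowth}) to choose $r\ge r_0$ with $\gamma\le|h|M(r)\le1/C_1$. Then
\[
\big|{\bf E}[e^{-hY}\,|\,\cF]\big|^2
={\bf E}\big[e^{-(Y+Y')\re h}\cos\big((Y-Y')\im h\big)\,\big|\,\cF\big]\le\beta
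\]
for a constant $\beta<1$.

For larger $|h|$, take $r=r_0$. The interior of $O_Q$ can be entirely open, or open except for one central site. So $Y$ takes two consecutive values, each with probability at least $\gamma$. Since $h$ stays away from $2\pi i\mathbb{Z}$, the same bound holds.

\smallskip
\noindent{\em Conclusion.}
The part of a large cluster that is not inside the circuits is $\cF$-measurable. So are its diameter, its first site, $G(\cC)$ and $J(\cC)$. Its size is an $\cF$-measurable number plus $\sum_{O_Q\subset\cC}Y_Q$.

In (\ref{polyform}), the event $x_1,\ldots,x_k\in\cC$ involves the interiors of at most $k$ circuits. Integrating over the other interiors gives a factor of modulus at most $\beta^{(J(\cC)-k)/2}$. Summing over the $x_i$ and over the clusters, we get
\[
|Z_T(h)|\le CT^{q-2}\,{\bf E}\big[V^k\beta^{J/2}\big].
\]
The lemma follows from the Cauchy-Schwarz inequality, (\ref{Vmoments}) and (\ref{manygood}).
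\eproof

\noindent{\em Proof of Theorem \ref{theoLattice}.}
Let $\rho\to\infty$, write $M=M(\rho)$, and put
\[
Z_\rho^*(\tau)=\rho^{2-q}M^{-k}Z(\tau/M),\qquad\re\tau=1,\quad|\im\tau|\le\pi M .
\]
Summing Lemma \ref{lemDecay} over dyadic $T$ gives $|Z(h)|\le Cr^{q-2}M(r)^k$. For $h=\tau/M$, the ratio $M/M(r)$ is of order $|\tau|$, so (\ref{Mgrowth}) gives $\gamma\le\rho/r\le C|\tau|$. Hence
\begin{equation}\label{domination}
|Z_\rho^*(\tau)|\le C|\tau|^{2-k}\le C|\tau|^{-2}.
\end{equation}

Fix $\tau$. By the lemma, the clusters of diameter outside $[\ep\rho,\rho/\ep]$ contribute an amount to $Z^*_\rho(\tau)$ that tends to $0$ with $\ep$, uniformly in $\rho$. For the remaining clusters, insert continuous cutoffs on the diameter and the position. The expression (\ref{polyform}) is continuous in the Hausdorff and weak topologies. The normalized sum over clusters is bounded in $L^2$ by (\ref{Vmoments}). So the convergence theorem recalled in Subsection \ref{ssectExamples} applies to its mean.

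Taking $P=R^q$ and $\tau=1$, and removing the cutoffs by monotone convergence, we find $\int R^qL^ke^{-L}d\hat\mu<\infty$ for every integer $q\ge0$. This is Point 3 of Definition \ref{defCRE}. For general $P$ we find
\[
\lim_{\rho\to\infty}Z_\rho^*(\tau)=a\int L^kP\,e^{-\tau L}d\hat\mu
=aB\,\E[P]\,\Gamma(\alpha)\,\tau^{-\alpha},\qquad\alpha=k+\frac{q-2}d ,
\]
where $a$ is the area per lattice site.

Put $\ell=n/M$. Fourier inversion gives
\[
n^kg_P(n)=\frac{\rho^{q-2}M^{k-1}}{2\pi}\int_{-\pi M}^{\pi M}Z_\rho^*(1+iy)\,e^{(1+iy)\ell}\,dy .
\]
By (\ref{domination}) and dominated convergence,
\begin{equation}\label{LLT}
g_P(n)=\frac{\rho^{q-2}}{M}\Big(aB\,\E[P]\,\ell^{(q-2)/d-1}+o(1)\Big),
\end{equation}
uniformly for $\ell$ in compact subsets of $(0,\infty)$. By (\ref{Mgrowth}), for each $n$ we can choose $\rho$ so that $\ell$ lies in a fixed compact set.

For $P=1$, (\ref{LLT}) shows that $g_1(\lfloor\lambda n\rfloor)/g_1(n)\to\lambda^{-1-2/d}$ for every $\lambda>0$. Thus $\PP(|\cC|=n)=ng_1(n)$ is regularly varying with index $-2/d=-96/91$. Since $\E_n[P]=g_P(n)/g_1(n)$, we obtain (\ref{latticeconv}) with $\rho_n=\rho\,\ell^{1/d}$. The limits (\ref{latticevalues}) follow from Theorem \ref{theoShape} with $d=91/48$ and $c=0$.
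\eproof

\section{Conclusion}\label{sectConclusion}

Conformal restriction determines the asphericity of a critical cluster or loop from its dimension when $c=0$, and gives an exact correction when $c\ne0$. The proof had two parts. The first was a Ward identity at fixed mass, obtained by centering the conformal derivatives on the random set. The second was a local limit theorem, which carries the result to lattice percolation clusters of exact size.

Several questions remain open. For lattice self-avoiding polygons, the value $8/35$ depends on their conjectured convergence to the SLE$_{8/3}$ loop. Our identities relate moments of equal order, so they do not give $\E[m_{11}^2]/\E[m_{11}]^2$. For $c\ne0$ they do not give the numerical value of the correction in (\ref{res4b}). It would be interesting to know whether the higher-spin conserved densities, whose geometric meaning is asked for in \cite{D}, determine the remaining constants in Theorem \ref{theoAll}.

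\begin{thebibliography}{99}

\bibitem{ACSW} Ang, M., Cai, G., Sun, X., Wu, B.: SLE loop measure and Liouville quantum gravity. {\tt arXiv:2409.16547}

\bibitem{AN} Aronovitz, J. A., Nelson, D. R.: Universal features of polymer shapes. J. Physique 47, 1445 (1986)

\bibitem{AS} Aronovitz, J. A., Stephen, M. J.: Universal features of the shapes of percolation clusters and lattice animals. J. Phys. A 20, 2539 (1987)

\bibitem{BJ} Baverez, G., Jego, A.: The CFT of SLE loop measures and the Kontsevich-Suhov conjecture. {\tt arXiv:2407.09080}

\bibitem{vdBC} van den Berg, J., Conijn, R.: The gaps between the sizes of large clusters in 2D critical percolation. Electron. Commun. Probab. 18 (2013)

\bibitem{BCKS} Borgs, C., Chayes, J. T., Kesten, H., Spencer, J.: Uniform boundedness of critical crossing probabilities implies hyperscaling. Random Structures Algorithms 15, 368 (1999)

\bibitem{CF} Camacho, C. J., Fisher, M. E.: Tunable fractal shapes in self-avoiding polygons and planar vesicles. Phys. Rev. Lett. 65, 9 (1990)

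\bibitem{CCK} Camia, F., Conijn, R., Kiss, D.: Conformal measure ensembles for percolation and the FK-Ising model. {\tt arXiv:1507.01371}, in: {\em Sojourns in Probability Theory and Statistical Physics II}, Springer (2019)

\bibitem{C} Cardy, J.: Mean area of self-avoiding loops. Phys. Rev. Lett. 72, 1580 (1994)

\bibitem{CS} Cardy, J., Saleur, H.: Universal distance ratios for two-dimensional polymers. J. Phys. A 22, L601 (1989)

\bibitem{CP} Chavez, A., Pickrell, D.: Werner's measure on self-avoiding loops and welding. SIGMA 10, 081 (2014)

\bibitem{DE} Diehl, H. W., Eisenriegler, E.: Universal shape ratios for open and closed random walks: exact results for all $d$. J. Phys. A 22, L87 (1989)

\bibitem{Dcalc} Doyon, B.: Calculus on manifolds of conformal maps and CFT. {\tt arXiv:1004.0138}, J. Phys. A 45, 315202 (2012)

\bibitem{D} Doyon, B.: Hypotrochoids in conformal restriction systems and Virasoro descendants. {\tt arXiv:1209.4860}

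\bibitem{DRC} Doyon, B., Riva, V., Cardy, J.: Identification of the stress-energy tensor through conformal restriction in SLE and related processes. Comm. Math. Phys. 268, 687 (2006)

\bibitem{DS} Duren, P. L., Schiffer, M.: The theory of the second variation in extremum problems for univalent functions. J. Analyse Math. 10, 193 (1962)

\bibitem{FVM} Family, F., Vicsek, T., Meakin, P.: Are random fractal clusters isotropic? Phys. Rev. Lett. 55, 641 (1985)

\bibitem{FL} Field, L. S., Lawler, G. F.: Reversed radial SLE and the Brownian loop measure. J. Stat. Phys. 150, 1030 (2013)

\bibitem{GPS} Garban, C., Pete, G., Schramm, O.: Pivotal, cluster, and interface measures for critical planar percolation. J. Amer. Math. Soc. 26, 939 (2013)

\bibitem{G} Goldman, A.: Le spectre de certaines mosa\"\i ques poissoniennes du plan et l'enveloppe convexe du pont brownien. Probab. Theory Related Fields 105, 57 (1996)

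\bibitem{GQW} Gordina, M., Qian, W., Wang, Y.: Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra. {\tt arXiv:2407.09426}

\bibitem{HY} Holden, N., Yuan, Y.: Regularity of the Schramm-Loewner evolution: up-to-constant variation and modulus of continuity. {\tt arXiv:2211.15609}

\bibitem{K} Kesten, H.: The incipient infinite cluster in two-dimensional percolation. Probab. Theory Related Fields 73, 369 (1986)

\bibitem{LR} Lawler, G. F., Rezaei, M. A.: Minkowski content and natural parameterization for the Schramm-Loewner evolution. Ann. Probab. 43, 1082 (2015)

\bibitem{LSW1} Lawler, G. F., Schramm, O., Werner, W.: One-arm exponent for critical 2D percolation. Electron. J. Probab. 7 (2002)

\bibitem{LSW2} Lawler, G. F., Schramm, O., Werner, W.: Conformal restriction: the chordal case. J. Amer. Math. Soc. 16, 917 (2003)

\bibitem{LW} Lawler, G. F., Werner, W.: The Brownian loop soup. Probab. Theory Related Fields 128, 565 (2004)

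\bibitem{MS} McKean, H. P., Singer, I. M.: Curvature and the eigenvalues of the Laplacian. J. Differential Geom. 1, 43 (1967)

\bibitem{QY} Quandt, S., Young, A. P.: The shape of two-dimensional percolation and Ising clusters. J. Phys. A 20, L851 (1987)

\bibitem{RG} Rudnick, J., Gaspari, G.: The asphericity of random walks. J. Phys. A 19, L191 (1986)

\bibitem{W} Werner, W.: The conformally invariant measure on self-avoiding loops. {\tt arXiv:math/0511605}, J. Amer. Math. Soc. 21, 137 (2008)

\bibitem{Z1} Zhan, D.: SLE loop measures. {\tt arXiv:1702.08026}, Probab. Theory Related Fields 179, 345 (2021)

\bibitem{Z2} Zhan, D.: Optimal H\"older continuity and dimension properties for SLE with Minkowski content parametrization. Probab. Theory Related Fields 175, 447 (2019)

\end{thebibliography}

\end{document}
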